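# Cancellation for local operators: the tenfold way, Wannier bases, and almost commuting real matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify gapped, exponentially local Hamiltonians on $\mathbb Z^d$ up to homotopy by cohomological invariants. The classification covers all ten symmetry classes, all dimensions and any fixed number of bands, and assumes no periodicity. It rests on an elementary cancellation lemma with two further consequences. Every time-reversal symmetric insulator in dimension $d\le3$, on a lattice or in the continuum, has an exponentially localized Wannier basis. Lin's theorem on almost commuting matrices holds for three and for four real symmetric matrices, with the optimal square-root bound.

## 1. Results and previous work

Write $\chi_x$ for the projection onto the site $x$. An operator $a$ is *exponentially local* if $\|\chi_xa\chi_y\|\le Ce^{-\mu|x-y|}$ for some $C,\mu>0$.

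### 1.1. Classification

De Nittis and Gomi [DG] describe the periodic phases of class DIII in dimensions one and two by cohomology classes. Their paper is part of a programme to find complete cohomological invariants for each symmetry class of Kitaev's table [Ki]. For further periodic results in dimension $d\le2$, see [MaMP].

Without periodicity, the best previous results are the following.

- Kubota [Ku] identified the *stable* phases, where trivial bands may be added, with the K-theory of the uniform Roe algebra.
- Kato, Kishimoto and Tsutaya [KKT] removed the stabilization for complex unitaries, which is class AIII. The complex K-groups are computed in [KKT] for $d\le 2$ and in [FA] in general.
- Chung and Shapiro [CS] gave a classification without stabilization in all ten classes, under the much weaker condition of "spherical locality". Their deformations need not keep the hopping short-ranged.

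Fix $d\ge1$, a symmetry class $s$, and a fibre $V=\mathbb C^N\ne0$ carrying its symmetries. We assume that $V$ admits an invertible Hamiltonian of this class, and fix one as reference. An *insulator* is an invertible, self-adjoint, exponentially local operator $H$ on $\ell^2(\mathbb Z^d)\otimes V$ with these symmetries. A *phase* is a class of insulators under norm-continuous paths with uniform $C,\mu$.

Let $\pi_s(p)$ be the entry of Kitaev's table in dimension $p$. It is $KO_{s-p}(\mathbb R)$ for $s=0,\dots,7$ (AI, BDI, D, DIII, AII, CII, C, CI), and $K_{s-p}(\mathbb C)$ for $s=0,1$ (A, AIII).

Let $H^q_b$ be the cohomology of the complex of *bounded* real cochains on the unit cubical complex of $\mathbb R^d$. For example, $H^1_b$ is the space of Lipschitz functions on $\mathbb Z^d$ modulo bounded functions.

The Fermi projection $P=1_{(-\infty,0)}(H)$ has a *density class* $\rho(H)=[x\mapsto\operatorname{tr}\chi_xP]\in H_b^d$. For $\rho\in H^d_b$, let $\rho^-$ and $\rho^+$ be the limits of the infimum and supremum of its averages over cubes of side $\ell\to\infty$. Put
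$$\Delta=\{\rho\in H^d_b:\ 0<\rho^-,\ \rho^+<N\}.$$
Call $H$ a *bulk* insulator if $\rho(H)\in\Delta$, so that occupied and empty states both have positive density everywhere. This is automatic outside the classes A, AI, AII.

**Theorem A.** *For all $d,s,V$, the phases of bulk insulators are in bijection with*
$$\pi_s(d)\ \times\prod_{0\le p<d,\ \ \pi_s(p)\cong\mathbb Z}H_b^{\,d-p},$$
*where the factor $p=0$, present only in classes A, AI and AII, is replaced by $\Delta$. The invariants are the strong index, the density class for $p=0$, and the Chern character classes defined in Section 5.3 for $p>0$.*

In the physical dimensions this gives:

| Class | $d=1$ | $d=2$ | $d=3$ |
|---|---|---|---|
| A | $\Delta$ | $\mathbb Z\times\Delta$ | $H^1_b\times\Delta$ |
| AIII | $\mathbb Z$ | $H^1_b$ | $\mathbb Z\times H^2_b$ |
| AI | $\Delta$ | $\Delta$ | $\Delta$ |
| BDI | $\mathbb Z$ | $H^1_b$ | $H^2_b$ |
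| D | $\mathbb Z_2$ | $\mathbb Z$ | $H^1_b$ |
| DIII | $\mathbb Z_2$ | $\mathbb Z_2$ | $\mathbb Z$ |
| AII | $\Delta$ | $\mathbb Z_2\times\Delta$ | $\mathbb Z_2\times\Delta$ |
| CII | $\mathbb Z$ | $H^1_b$ | $\mathbb Z_2\times H^2_b$ |
| C | $0$ | $\mathbb Z$ | $H^1_b$ |
| CI | $0$ | $0$ | $\mathbb Z$ |

Thus integer weak invariants survive disorder as bounded cohomology classes. Weak $\mathbb Z_2$ invariants do not survive, nor do few-band invariants such as the Hopf invariant.

The groups $H^q_b$ are divisible, so every additive homotopy invariant with values in $\mathbb Z$ or a finite group factors through the strong index. In class DIII with $d=1$, the strong index is therefore the mod 2 Toeplitz index. By the index theorem of [DG], it extends their invariant $\nu$.

### 1.2. Wannier bases

Let $\mathcal H=\bigoplus_{x\in\mathbb Z^d}\mathcal H_x$ with arbitrary complex Hilbert spaces $\mathcal H_x$. This includes $L^2(\mathbb R^d)$.

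An *exponential Wannier basis* for a projection $P$ is an orthonormal basis of its range, with finitely many vectors assigned to each centre $x$, such that
$$\|\chi_y\psi\|\le C'e^{-\mu'|x-y|}$$
for every unit vector $\psi$ in the span of those centred at $x$. When $\sup_x\operatorname{tr}\chi_xP<\infty$, this is the usual definition.

For periodic time-reversal symmetric systems with $d\le3$, such bases exist by [BPCMM]. Without periodicity they were known for $d=1$ [NN], and in higher dimensions under an additional spectral hypothesis [LSW]. Bols [Bo] recently proved that on the lattice $\mathbb Z^2$ they exist exactly when the Chern number vanishes. The corresponding continuum conjecture is stated in [MMP], which proves the necessity.

**Theorem B.** *Let $P$ be an exponentially local projection, with constants $C,\mu$, such that each $\chi_xP$ is compact.*

1. *Suppose that $d\le3$ and that $P$ commutes with an on-site antiunitary $\mathsf T$ with $\mathsf T^2=\pm1$. Then $P$ has an exponential Wannier basis, with $C',\mu'$ depending only on $C,\mu$. If $\mathsf T^2=1$, the basis can be chosen real.*
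2. *If $d=2$, with no symmetry assumed, $P$ has an exponential Wannier basis if and only if its Chern number vanishes.*

By the Combes–Thomas estimate, part 1 applies to every bounded isolated part of the spectrum of a Schrödinger operator on $\mathbb R^3$ with an arbitrary bounded real potential. Theorem 8 gives the exact obstruction in every dimension.

### 1.3. Almost commuting matrices

Lin [Li] proved that two almost commuting Hermitian matrices are close to commuting ones, uniformly in their size. Kachkovskiy and Safarov [KS] obtained the optimal bound. Loring and Sørensen [LS] treated two real symmetric matrices, and Herrera [He] treated pairs with other symmetries.

The statement fails for three Hermitian matrices [Da], and there are obstructions for longer real tuples [BLR]. To my knowledge, the cases of three and four unrestricted real symmetric matrices were open.

**Theorem C.** *There is an absolute constant $C$ with the following property. If $A_1,\dots,A_4$ are real symmetric matrices of any size with $\|[A_i,A_j]\|\le\delta$, then there are commuting real symmetric matrices $A_j'$ with*
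$$\|A_j-A_j'\|\le C\delta^{1/2}.$$
*For five real symmetric contractions there is no bound tending to $0$ with $\delta$.*

The exponent $1/2$ is optimal by scaling. The constants in Theorems B and C come from an argument by contradiction and are not explicit.

The new ingredient in all three theorems is Lemma 1. It yields cancellation in the spirit of Bass [Ba] and Rieffel [Ri], but needs no bound on the number of states per site. We quote five standard facts from K-theory, labelled (K1)–(K5), and do not use Lin's theorem. The connection between Wannier bases and almost commuting matrices is due to Hastings and Loring [HL].

## 2. General position

### 2.1. Conventions

Let $\Lambda$ be a disjoint union of at most countably many copies of $\mathbb Z^d$. Each copy has the sup metric, and different copies are infinitely far apart. Allowing several copies will give uniform constants.

Fix a finite group $\Gamma$. A *space* is a real Hilbert space $\bigoplus_{x\in\Lambda}\mathcal H_x$ with an orthogonal representation of $\Gamma$ on each $\mathcal H_x$. All operators in this section are $\Gamma$-linear. Complex Hilbert spaces are included by taking $\Gamma=\langle i\rangle$.

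An operator has *range $R$* if $\chi_xa\chi_y=0$ for $|x-y|>R$. It is *local* if it is a norm limit of bounded finite-range operators. A *module* is the image of a local projection, and all maps between modules are local. We write $M\cong M'$ if there is a unitary $M\to M'$, and $M\lesssim M'$ if there is an isometry. A space is *atomic* if every $\mathcal H_x$ is finite-dimensional.

We use five elementary facts.

**(F1)** Moving the summands of an atomic space by a bounded distance gives an isomorphic space. We call this *regrouping*.

**(F2)** If $a$ is bounded below, then $\operatorname{pol}(a)=a(a^*a)^{-1/2}$ is an isometry depending continuously on $a$.

**(F3)** Isometries $v,w$ with $\|v^*w\|<1$ are joined by the path $\operatorname{pol}(v\cos t+w\sin t)$, $0\le t\le\pi/2$.

**(F4)** If $w:E\to M$ is an isometry close to $v$, then the unitary $\operatorname{pol}\big(wv^*+(1-ww^*)(1-vv^*)\big)$ carries $v$ to $w$. Hence $U\mapsto Uv$ is a fibre bundle from the unitary group of $M$ onto a union of path components of the space of isometries. Its fibre is the unitary group of $(vE)^\perp$. In particular, homotopic isometries differ by a unitary connected to $1$, and have isomorphic complements.

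**(F5)** Tile $\Lambda$ by cubes of side $R$. Each cube is *adjacent* to $3^d$ cubes, including itself, and an operator of range $R$ connects only adjacent cubes. The cubes split into $2^d$ colours, with distinct cubes of one colour non-adjacent. If $P$ is within $\varepsilon$ of an operator of range $R$, and $\chi=\sum\chi_B$ over pairwise non-adjacent cubes, then
$$\Big\|\chi P\chi-\sum\chi_BP\chi_B\Big\|\le2\varepsilon.$$

### 2.2. The main lemma

Throughout the paper, $k=3^d+2$. Let $W$ be a finite-dimensional representation of $\Gamma$. Counting multiplicities of irreducibles shows:

$(*)$ The kernel of a $\Gamma$-linear map $W^a\to W^b$ with $a\ge b$ contains an isometric copy of $W^{a-b}$.

Let $\iota$ denote the inclusion of $E$ as the first summand of a power of $E$.

**Lemma 1.** *Let $E_x=W^{n_x}$, where the $n_x$ are finite but possibly unbounded. For any module $M$ and any isometries $v,w:E^k\to M$, the isometries $v\iota$ and $w\iota$ are homotopic.*

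*Proof.* Choose $a$ of finite range $R$ with $\|v^*w-a\|<1/2$. Tile by cubes $B$ of side $R$ and write $E_B=W^{n_B}$. Well-order the cubes so that $n_B$ is nondecreasing.

We choose recursively isometries $\alpha_B,\beta_B:E_B\to E_B^k$, with images in the last $k-1$ summands, such that
$$\alpha_B^*\,a\,\beta_{B'}=0\qquad\text{for all }B,B'.$$
At the cube $B$ we choose $\alpha_B$ first and then $\beta_B$. In each case the conditions involving earlier choices require the image to lie in the kernel of a map
$$W^{(3^d+1)n_B}\longrightarrow\bigoplus_{B'}E_{B'}.$$
Here $B'$ runs over adjacent cubes that are not later than $B$. There are at most $3^d$ of them, and each has $n_{B'}\le n_B$. So the choice is possible by $(*)$.

Put $\alpha=\bigoplus\alpha_B$ and $\beta=\bigoplus\beta_B$. These are finite-range isometries, and
$$(v\iota)^*v\alpha=0,\qquad\|(v\alpha)^*w\beta\|<\tfrac12,\qquad(w\beta)^*w\iota=0.$$
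Apply (F3) three times. ∎

**Corollary 2.** *Let $E$ be as in Lemma 1. If $E^k\lesssim M$, $E^k\lesssim M'$ and $M\oplus E^m\cong M'\oplus E^m$, then $M\cong M'$.*

*Proof.* By induction we may take $m=1$. The two embeddings of $E$ in $M\oplus E\cong M'\oplus E$ both extend to isometries of $E^k$. They are homotopic by Lemma 1, so their complements are isomorphic by (F4). ∎

**Lemma 3.** *Let $\Lambda=\mathbb Z^d$, $E=\ell^2(L\mathbb Z^d)\otimes W$ and $E^{2k}\lesssim M$. Then every loop of isometries $v_t:E\to M$ is null-homotopic.*

*Proof.* Fix an isometry $w:E^{2k}\to M$. Divide the circle into finitely many arcs $[t_j,t_{j+1}]$, at least three, with finite-range operators $a_j$ such that $\|v_t^*w-a_j\|<1/2$ on the $j$th arc. Let $R$ be a common range that is a multiple of $L$. Then $E_B\cong W^n$ with the same $n$ for all cubes of side $R$.

Choose successively cube-diagonal isometries $\beta_j:E\to E^{2k}$, with images in the last $2k-1$ summands. We require $a_{j-1}\beta_j=a_j\beta_j=0$, and that $\beta_j$ be orthogonal to whichever of $\beta_{j\pm1}$ have already been chosen. On each cube this asks for a copy of $W^n$ in the kernel of a map
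$$W^{(2\cdot3^d+3)n}\longrightarrow W^{(2\cdot3^d+2)n},$$
which exists by $(*)$.

On the $j$th arc, rotate $\beta_j$ into $\beta_{j+1}$. This gives a loop $\beta_t$ with $\|v_t^*w\beta_t\|<1/2$ and $\iota^*\beta_t=0$. By (F3), the loop $v_t$ is freely homotopic to $w\beta_t$, and then to the constant loop $w\iota$. ∎

The next lemma is a form of Löwdin orthonormalization; compare [Bo]. Let $X_j$ act on $\mathcal H_x$ by the $j$th coordinate of $x$.

**Lemma 4.** *Let $P_0,P_1$ be local projections with isomorphic images. If both are exponentially local, the isomorphism can be chosen exponentially local. If both have bounded commutators with all $X_j$, it can be chosen with the same property.*

*Proof.* Approximate an isomorphism within $1/5$ by a finite-range operator $u$. Put $b=P_1uP_0$ and $a=P_0-b^*b$, so that $\|a\|<1/2$. Then
$$\operatorname{pol}(b)=b\sum_{n\ge0}c_na^n,\qquad 0\le c_n\le1,$$
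is an isomorphism between the images.

In the first case, $a$ and $b$ are exponentially local. For small $\lambda\in\mathbb R^d$, the operator with entries $e^{\lambda\cdot(x-y)}\chi_xa\chi_y$ has norm at most $3/4$. Hence $\|\chi_xa^n\chi_y\|\le(3/4)^ne^{-\mu'|x-y|}$ for some $\mu'>0$.

In the second case, $\|[X_j,a^n]\|\le n2^{1-n}\|[X_j,a]\|$. In both cases, sum the series. ∎

## 3. When is a module atomic?

In this section all spaces are over $\mathbb F=\mathbb R$ or $\mathbb C$, and $W=\mathbb F$. The use of Hall's marriage theorem below is familiar from coarse geometry [Wh].

**Lemma 5.** *If $E\lesssim F$ are atomic, then $F\cong E\oplus E'$ for some atomic $E'$.*

*Proof.* A close approximation of the isometry, of some range $R$, is injective. So for every finite set $S$ of sites, $\dim E_S$ is at most the dimension of $F$ over the $R$-neighbourhood of $S$. Hall's theorem for locally finite graphs gives an injection of an on-site orthonormal basis of $E$ into one of $F$, moving sites by at most $R$. The unused basis vectors span $E'$. ∎

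Write $E\preceq F$ if $E\lesssim F^m$ for some $m$. For atomic spaces, the inequality in the last proof and regrouping show that this is equivalent to
$$\dim E_x\le C\sum_{|y-x|\le C}\dim F_y\quad\text{for some }C\text{ and all }x.\tag{1}$$

**Lemma 6.** *Let $M$ be the image of a local projection $P$ with every $\chi_xP$ compact. There are atomic $F,F'$ with*
$$F'\lesssim M\lesssim F\preceq F'.$$
*If $P$ has finite rank on each copy of $\mathbb Z^d$, then $F$ has finite support on each copy.*

*Proof.* Put $\varepsilon=2^{-d}/6$ and choose cubes as in (F5). Let $F_B$ be the spectral subspace of $\chi_BP\chi_B$ for $[3\varepsilon,1]$. It has finite dimension, at most $\operatorname{tr}(\chi_BP)/3\varepsilon$, which gives the last assertion. Place $F_B$ at a site of $B$, put $F=\bigoplus F_B$, and let $f$ be the projection onto it.

Let $g$ be the part of $1-f$ over the cubes of one colour. By (F5), $\|PgP\|=\|gPg\|\le5\varepsilon$. Summing over colours gives $\|P(1-f)P\|\le5/6$. Thus $f:M\to F$ is bounded below, and $M\lesssim F$.

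There is a family $\mathcal T$ of pairwise non-adjacent cubes such that each cube $B$ is adjacent to some $B'\in\mathcal T$ with $\dim F_{B'}\ge\dim F_B$. For finitely many cubes, choose $\mathcal T$ greedily in order of decreasing dimension. The general case follows by compactness, since each condition involves finitely many cubes.

Put $F'=\bigoplus_{B\in\mathcal T}F_B$. Then $F\preceq F'$ by (1). By (F5), the compression of $P$ to $F'$ is at least $\varepsilon$, so $F'\lesssim M$. ∎

**Proposition 7.** *Suppose that $M\oplus G\cong G'$, $F'\lesssim M$ and $G'\preceq F'$, where $G,G',F'$ are atomic. Then $M$ is isomorphic to an atomic space.*

*Proof.* There is an isometry $u:G\oplus F'\to G'$ with $M\cong(uG)^\perp$. Choose $R$ so that $u$ is within $1/2$ of an operator $u'$ of range $R$, and (1) holds for $G',F'$ with $C=R$. The isometry $\operatorname{pol}(u')$ is homotopic to $u$, so by (F4) we may assume $u=\operatorname{pol}(u')$.

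Let $S$ be the union of the supports of $G,G',F'$. Divide $S$ into *clusters*, the components under steps of length at most $R$. Then $u$, and hence $M$, is a direct sum over clusters. Every point of $S$ is within $2R$ of a point of $\operatorname{supp}F'$ in its own cluster, by (1) and the injectivity of $u'$.

A cluster over which $\dim F'<k$ has at most $k(4R+1)^d$ points. Such clusters have uniformly bounded diameter, so the part of $M$ over them is atomic after regrouping. Discard them. The hypotheses still hold for what remains.

Now every ball of radius $r=5kR$ centred in $S$ carries at least $k$ dimensions of $F'$. This is clear if the ball contains the cluster of its centre. Otherwise a chain in that cluster leaves the ball. The chain contains $k$ points at mutual distance greater than $4R$ and within $r-2R$ of the centre, and each is within $2R$ of $\operatorname{supp}F'$.

Take a maximal subset of $S$ with mutual distances greater than $2r$, and move each summand of $F'$ to a nearest point of it. After this regrouping, every nonzero $F'_y$ has dimension at least $k$. Let $E$ be atomic with $\dim E_y=\lfloor\dim F_y'/k\rfloor$. Then $E^k\lesssim F'\lesssim E^{2k}$.

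By Lemma 5, $G'\cong G\oplus F'\oplus G''$ with $G''$ atomic. Also $G\preceq E$, so $G$ is a summand of some $E^m$. Adding its complement to both sides of $M\oplus G\cong G'$ gives
$$M\oplus E^m\cong(F'\oplus G'')\oplus E^m.$$
Corollary 2 gives $M\cong F'\oplus G''$. ∎

### The obstruction

Let $M,F,F'$ be as in Lemma 6. Let $\mathcal M$ be the group of functions $m:\Lambda\to\mathbb Z$ such that $|m_x|\le C\sum_{|y-x|\le C}\dim F_y$ for some $C$ and all $x$.

On $\ell^2(\Lambda;\ell^2(\mathbb N;\mathbb F))$, let $\mathcal D$ be the closure of the bounded on-site operators $(a_x)$ whose rank function lies in $\mathcal M$. It is the closure of a directed union of corners
$$\prod_xM_{m_x}(\mathbb F),\qquad 0\le m\in\mathcal M.\tag{2}$$

Translations preserve $\mathcal D$, and we put $\mathcal B=\mathcal D\rtimes\mathbb Z^d$. This algebra acts on the same Hilbert space by local operators. The action is faithful, because taking the on-site part implements the canonical faithful expectation onto $\mathcal D$.

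After embedding $F$ on-site, $\mathcal B$ contains all local operators on $F$. Since $M\lesssim F$, we get a class $[M]\in K_0(\mathcal B)$, using real K-theory if $\mathbb F=\mathbb R$. Let $o(M)$ be its image in
$$\mathcal O=\operatorname{coker}\big(K_0(\mathcal D)\to K_0(\mathcal B)\big).$$

**Theorem 8.** *In every dimension, $M$ is isomorphic to an atomic space if and only if $o(M)=0$.*

*Proof.* If $M\cong E$ with $E$ atomic, then $E\lesssim F$. So $\dim E\in\mathcal M$, the isomorphism lies in $\mathcal B$, and $o(M)=0$.

For the converse, note that the projections of $\mathcal D$ form an approximate unit for both $\mathcal D$ and $\mathcal B$. Hence both $K_0$ groups are Grothendieck groups of projections. Moreover, every projection in a matrix algebra over $\mathcal B$ is equivalent to a subprojection of an atomic space with dimension function in $\mathcal M$.

Thus $o(M)=0$ gives $M\oplus G_0\oplus M'\cong G_1\oplus M'$ and $M'\lesssim G_2$, where the $G_i\preceq F$ are atomic. Adding the complement of $M'$ in $G_2$ gives
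$$M\oplus G_0\oplus G_2\cong G_1\oplus G_2\preceq F'.$$
Apply Proposition 7. ∎

We compute $\mathcal O$ with three standard results.

**(K1)** [PV, Sc] For an automorphism $\alpha$ of a real C\*-algebra $A$, there is an exact sequence
$$KO_j(A)\to KO_j(A\rtimes\mathbb Z)\to KO_{j-1}(A)\xrightarrow{1-\alpha_*}KO_{j-1}(A),$$
whose first map is induced by inclusion.

**(K2)** [BL] For a unital real C\*-algebra $A$, we have $KO_{-4}(A)=KO_0(A\otimes\mathbb H)$. The groups $KO_{-3}$, $KO_{-2}$, $KO_{-1}$ consist, respectively, of the stable homotopy classes of unitary matrices over $A\otimes\mathbb H$, skew-adjoint unitary matrices over $A\otimes\mathbb H$, and symmetric unitary matrices over $A\otimes\mathbb C$.

**(K3)** [Ka] For a complex C\*-algebra $A$ with a $\mathbb Z^d$-action, there is a spectral sequence $H_p(\mathbb Z^d;K_q(A))\Rightarrow K_{p+q}(A\rtimes\mathbb Z^d)$. The bottom term of its filtration is the image of $K_*(A)$.

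**Proposition 9.**

1. *If $\mathbb F=\mathbb R$ and $d\le3$, then $\mathcal O=0$.*
2. *If $\mathbb F=\mathbb R$, $d=4$, and $F$ has finite support on each copy, then $\mathcal O=0$.*
3. *If $\mathbb F=\mathbb C$ and $d\le3$, then $\mathcal O$ embeds in $H_2(\mathbb Z^d;\mathcal M)$, and this group has no 2-torsion.*

*Proof.* Let $\mathbb F=\mathbb R$. We use three normal forms for matrices:

- a quaternionic unitary is $e^a$ with $a^*=-a$ and $\|a\|\le\pi$;
- a skew-adjoint quaternionic unitary is $u\,i\,u^*$ with $u$ unitary;
- a symmetric complex unitary is $e^{ih}$ with $h$ real symmetric and $\|h\|\le\pi$.

The bounds do not depend on the size. So the three sets of matrices in (K2) are path connected over each algebra (2). Projections are classified by their rank functions. By continuity of K-theory,
$$KO_{-1}(\mathcal D)=KO_{-2}(\mathcal D)=KO_{-3}(\mathcal D)=0,\qquad KO_{-4}(\mathcal D)=\mathcal M.$$

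Write $\mathcal B_r=\mathcal D\rtimes\mathbb Z^r$, so that $\mathcal B_{r+1}=\mathcal B_r\rtimes\mathbb Z$. By (K1) and induction, $KO_j(\mathcal B_r)=0$ for $r-3\le j\le-1$. Also by (K1), the map $KO_0(\mathcal B_r)\to KO_0(\mathcal B_{r+1})$ is onto whenever $KO_{-1}(\mathcal B_r)=0$. This proves part 1.

In part 2, no nonzero element of $\mathcal M$ is invariant under the first translation. So (K1) also gives $KO_{-3}(\mathcal B_1)=0$. Hence $KO_j(\mathcal B_r)=0$ for $r\ge1$ and $r-4\le j\le-1$, which proves part 2.

For $\mathbb F=\mathbb C$, the same reasoning gives $K_1(\mathcal D)=0$ and $K_0(\mathcal D)=\mathcal M$. The embedding follows from (K3), since no differential enters the column $p=2$ when $d\le3$. By Poincaré duality, $H_2(\mathbb Z^d;\mathcal M)=H^{d-2}(\mathbb Z^d;\mathcal M)$, which is torsion-free for $d\le2$.

For $d=3$, the 2-torsion of $H^1(\mathbb Z^3;\mathcal M)$ is the cokernel of $\mathcal M^{\mathbb Z^3}\to(\mathcal M/2\mathcal M)^{\mathbb Z^3}$. If $m$ is invariant modulo 2, its $\{0,1\}$-valued parity function is an invariant lift in $\mathcal M$. So the cokernel vanishes. ∎

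## 4. Proofs of Theorems B and C

### Proof of Theorem B

An exponential Wannier basis amounts to an exponentially local isometry from an atomic space onto $M=\operatorname{ran}P$. By Lemma 4 and Theorem 8, one exists if and only if $o(M)=0$.

*Part 1.* If $\mathsf T^2=1$, restrict to the real space of $\mathsf T$-fixed vectors and use Proposition 9(1).

If $\mathsf T^2=-1$, then $P\oplus P$ commutes with the antiunitary $(\xi,\eta)\mapsto(-\mathsf T\eta,\mathsf T\xi)$, whose square is $1$. By the first case, $M\oplus M$ is isomorphic to an atomic space. Hence $2o(M)=0$ in the complex group $\mathcal O$, and Proposition 9(3) gives $o(M)=0$.

Suppose that the constants were not uniform. Then there would be projections $P_n$, with the same $d,C,\mu$ and sign of $\mathsf T^2$, such that $P_n$ has no basis of the required kind with $C'=n$ and $\mu'=1/n$. Put $P_n$ on the $n$th copy of $\mathbb Z^d$ in $\Lambda$. The preceding argument applies to $\bigoplus P_n$ and gives bases for all $P_n$ with common constants. This is a contradiction.

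*Part 2.* The Chern number is the Fredholm index of $PuP$ on $M$. Here $u$ acts on $\mathcal H_x$ by the phase of $x_1+ix_2$, and by $1$ at the origin. The operator $u$ commutes modulo compacts with every local, locally compact operator. So the index defines a homomorphism $K_0(\mathcal B)\to\mathbb Z$. It vanishes on the image of $K_0(\mathcal D)$ and therefore factors through $\mathcal O$.

By Proposition 9(3), $\mathcal O$ embeds in the group of constant functions in $\mathcal M$. If $1\notin\mathcal M$, then $\mathcal O=0$. If $1\in\mathcal M$, then $\mathcal B$ contains the Fermi projection of a periodic Chern insulator, so the index is a nonzero homomorphism on $\mathcal O\subset\mathbb Z$. In both cases the index is injective on $\mathcal O$. ∎

### Proof of Theorem C

By scaling, take $\delta=1$. Fix a real, even $\varphi\in C_c^\infty(\mathbb R^4)$ with $\|\varphi\|_2=1$. For $n\times n$ matrices $A_j$, define $Z:\mathbb R^n\to L^2(\mathbb R^4;\mathbb R^n)$ through its Fourier transform:
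$$\widehat{Z\xi}(\omega)=\varphi(\omega)U(\omega)\xi,\qquad U(\omega)=e^{-i\omega_1A_1}\cdots e^{-i\omega_4A_4}.$$
The function $Z\xi$ is real because $U(-\omega)=\overline{U(\omega)}$, and $Z$ is an isometry. Since $\|[A_j,e^{-itA_l}]\|\le|t|$, we have
$$\|i\partial_jU(\omega)-U(\omega)A_j\|\le|\omega|_1.$$

Divide $\mathbb R^4$ into unit cubes, so that $X_j$ is multiplication by $\lfloor x_j\rfloor$. Then
$$\|X_jZ-ZA_j\|\le c:=1+\|\nabla\varphi\|_2+\big\||\omega|_1\varphi\big\|_2.\tag{3}$$
Hence the finite-rank projection $P=ZZ^*$ satisfies $\|[X_j,P]\|\le2c$.

Suppose there is a sequence of quadruples with $\delta=1$ whose distance from the commuting real symmetric quadruples tends to infinity. Put their projections on different copies of $\mathbb Z^4$, and let $P$ now denote the direct sum.

In the complexification, the function $\theta\mapsto e^{i\theta\cdot X}Pe^{-i\theta\cdot X}$ is Lipschitz on the 4-torus. Its Fejér means at $\theta=0$ are real finite-range operators converging to $P$ in norm. So $P$ is local.

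By Lemma 6, Proposition 9(2), Theorem 8 and Lemma 4, there are a real atomic space $E$ and an isometry $v$ of $E$ onto $\operatorname{ran}P$ with $\|X_jv-vX_j\|\le c'<\infty$. On each copy, $O=Z^*v$ is an orthogonal isomorphism onto $\mathbb R^n$. By (3),
$$\|A_jO-OX_j\|\le c+c'.$$
The matrices $OX_jO^*$ are real symmetric, commute, and lie within $c+c'$ of the $A_j$. This bound is the same for every member of the sequence, a contradiction.

*Five matrices.* For completeness we check the standard "fuzzy four-sphere" example; compare [BLR]. Let $\gamma_1,\dots,\gamma_5$ be anticommuting self-adjoint unitaries on $\mathbb C^4=\mathbb H^2$ that commute with the quaternionic structure $J$. For even $n$, consider
$$A_a=\frac1n\sum_{i=1}^n\gamma_a^{(i)}\quad\text{on }S_n=\operatorname{Sym}^n\mathbb C^4.$$
These contractions commute with the real structure $J^{\otimes n}$, and their commutators have norm at most $2/n$. Put $D=\sum_a\gamma_a\otimes A_a$.

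The Fierz identity reads $\sum_a\gamma_a\otimes\gamma_a=2\sigma-1+8e$, where $\sigma$ is the flip and $e$ projects onto the $Sp(2)$-invariant vector. On $\mathbb C^4\otimes S_n$, the operator $\sum_i\sigma_{0i}$ equals $n$ on $S_{n+1}$ and $-1$ on its complement. The operator $\sum_ie_{0i}$ factors through the contraction onto the irreducible representation $S_{n-1}$. It is therefore a scalar on one copy of $S_{n-1}$ and zero elsewhere, and $\operatorname{tr}D=0$ determines the scalar.

It follows that $nD$ equals $n$ on $S_{n+1}$, $n+4$ on $S_{n-1}$, and $-(n+2)$ on the rest. So $|D|\ge1$, and the signature of $D$ is
$$2(\dim S_{n+1}+\dim S_{n-1})-4\dim S_n=2(n+2)\ne0.$$
For commuting self-adjoint $A'_a$, the spectrum of $\sum\gamma_a\otimes A'_a$ is symmetric about zero. Hence $\max_a\|A_a-A'_a\|\ge1/5$. ∎

## 5. Proof of Theorem A

### 5.1. Hamiltonians as modules

From now on $\Lambda=\mathbb Z^d$ and $\mathcal H=\ell^2(\mathbb Z^d)\otimes V$.

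By averaging, finite-range approximations of a local Hamiltonian can be chosen self-adjoint and with the same symmetries. A path of local invertible Hamiltonians can therefore be replaced by a piecewise linear path whose interior vertices have finite range. Also, $H$ is joined linearly to $Q=\operatorname{sgn}H$. So phases are exactly the path components of the space of local *flat* Hamiltonians, meaning those with $Q^2=1$.

Let $\Gamma_0$ be the finite group generated by $i$ and whichever of time reversal $\mathsf T$, particle-hole conjugation $\mathsf C$ and chiral symmetry $\mathsf S$ are present, with their standard relations. Let $c:\Gamma_0\to\{\pm1\}$ be the character with $gQ=c(g)Qg$. Form $\Gamma_1$ by adjoining an involution $\gamma$ with $g\gamma=c(g)\gamma g$. We consider only representations in which $i^2$ acts as $-1$.

A flat local Hamiltonian makes $(\mathcal H,Q)$ a $\Gamma_1$-module in the sense of Section 2. Indeed, $\xi\mapsto(\xi,Q\xi)/\sqrt2$ embeds it in $\mathcal H\oplus\mathcal H$, where $g\in\Gamma_0$ acts on-site by $g\oplus c(g)g$ and $\gamma$ acts by the flip. Maps of $\Gamma_1$-modules are the local $\Gamma_0$-linear maps that intertwine the Hamiltonians.

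In classes A, AI and AII, the group $\Gamma_1$ has two irreducible real representations, distinguished by $\gamma=\pm1$. In the other seven classes it has only one. To see this, note that the centre of its real group algebra, with $i^2=-1$ imposed, is spanned by the central monomials. This centre is $\mathbb R[i]$ in AIII, $\mathbb R[i\gamma]$ in D and C, and $\mathbb R$ in the remaining four classes. Each of these is a field.

Let $W$ be the sum of the irreducibles, each taken once, and put $E_L=\ell^2(L\mathbb Z^d)\otimes W$, with Hamiltonian $\gamma$. Regrouping gives $E_1\cong E_L^{L^d}$. Since $W\subset V^2$ as $\Gamma_0$-representations, it also gives
$$E_L^{2k}\lesssim\mathcal H\quad\text{as }\Gamma_0\text{-modules, for all large }L.\tag{4}$$

Let $\mathcal A=\ell^\infty(\mathbb Z^d;\mathbb R)\rtimes\mathbb Z^d$ be the real uniform Roe algebra. Put $\mathcal K=KO_s(\mathcal A)$ in the real classes and $\mathcal K=K_s(\mathcal A\otimes\mathbb C)$ in the complex ones. The known stable classification is as follows.

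**(K4)** [Ku, Ke] Each flat local Hamiltonian has an additive, homotopy invariant class $[Q]\in\mathcal K$. In A, AI and AII it is the class of the Fermi projection. Otherwise it is taken relative to the on-site reference. Two Hamiltonians on $\mathcal H$ have the same class if and only if they become homotopic after adding some $E_1^m$. Every element of $\mathcal K$ equals $[Q']-m[E_1]$ for some $m$ and some $Q'$ on $\mathcal H\oplus E_1^m$.

### 5.2. Removing the stabilization

For a local projection $\Pi$ on a space with bounded fibre dimensions, put
$$\operatorname{dens}\Pi=\liminf_{\ell\to\infty}\ \inf_B\ \ell^{-d}\operatorname{tr}_{\mathbb R}(\chi_B\Pi),$$
where $B$ runs over cubes of side $\ell$. This is an isomorphism invariant. Indeed, $\operatorname{tr}(\chi_Bab)-\operatorname{tr}(\chi_Bba)$ is $O(\ell^{d-1})$ for finite-range $a,b$, and hence is uniformly $o(\ell^d)$ for local $a,b$. The bulk condition says that both projections $(1\pm Q)/2$ have positive density.

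**Lemma 10.** *For every $\delta>0$ there is $L_0$ with the following property. Let $Q$ be a flat local Hamiltonian on a space $\mathcal H'$ with bounded fibre dimensions, and suppose $\operatorname{dens}\frac{1\pm Q}2\ge\delta$. Then $E_L^k\lesssim(\mathcal H',Q)$ for all $L\ge L_0$.*

*Proof.* Fix an irreducible $W'\subset W$. Let $\Pi$ be the projection onto the $W'$-isotypic part of the module inside $\mathcal H'\oplus\mathcal H'$. Then $\operatorname{dens}\Pi\ge\delta$. Let $N'$ bound the real fibre dimensions of $\mathcal H'\oplus\mathcal H'$, and put $\eta=\delta/4N'$.

Choose a multiple $R$ of $L$ so large that $\Pi$ is within $\eta/3$ of an operator of range $R$, and $\operatorname{tr}_{\mathbb R}\chi_B\Pi\ge\frac34\delta R^d$ on all cubes of side $R$. The spectral subspace $F_B$ of $\chi_B\Pi\chi_B$ for $[\eta,1]$ is a multiple of $W'$, of real dimension at least $\delta R^d/2$.

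By (F5), the sum of the $F_B$ over one colour embeds in the image of $\Pi$. Each cube of side $2R$ thus supplies at least $\delta R^d/(2\dim W)$ copies of $W'$. The space $E_L^k$ needs $k(2R/L)^d$ copies there. So it suffices that $L^d\ge2^{d+1}k\dim W/\delta$. ∎

It is important below that $L_0$ does not depend on how local $Q$ is.

**Proposition 11.** *Bulk flat Hamiltonians $Q_0,Q_1$ on $\mathcal H$ with $[Q_0]=[Q_1]$ are homotopic.*

*Proof.* Choose $L$ so that $E=E_L$ satisfies (4) and $E^k\lesssim(\mathcal H,Q_j)$ for $j=0,1$. By (K4) and regrouping, $Q_0$ and $Q_1$ become homotopic after adding finitely many copies of $E$. Both conditions on $E$ persist when copies of $E$ are added. It therefore suffices to remove one copy.

For nearby flat $Q,Q'$, the $\Gamma_0$-linear unitary $\operatorname{pol}(1+Q'Q)$ conjugates $Q$ to $Q'$. So the homotopy lifts to a path $U_t$ of $\Gamma_0$-linear unitaries of $\mathcal H\oplus E$ with
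$$U_0=1,\qquad U_1(Q_0\oplus\gamma)U_1^*=Q_1\oplus\gamma.$$

Let $e:E\to\mathcal H\oplus E$ be the inclusion. Both $e$ and $U_1e$ are $\Gamma_1$-linear isometries into $(\mathcal H\oplus E,Q_1\oplus\gamma)$, and both extend to $E^k$. By Lemma 1 and (F4) for $\Gamma_1$, we can prolong the path, using unitaries that commute with $Q_1\oplus\gamma$, so that $U_1e=e$. Then $U_1=U\oplus1$ with $UQ_0U^*=Q_1$.

Now $U_te$ is a loop of $\Gamma_0$-linear isometries. It is null-homotopic by (4) and Lemma 3. The homotopy sequence of the bundle (F4) shows that $U$ is connected to $1$ through $\Gamma_0$-linear unitaries of $\mathcal H$. Conjugating $Q_0$ along this path joins it to $Q_1$. ∎

In classes A, AI and AII, the density class defines a homomorphism $\rho:\mathcal K\to H^d_b$. To check this, recall that Fermi projections of insulators are exponentially local, by the Combes–Thomas estimate. If two of them have the same class, then after adding on-site bands Lemma 4 gives an exponentially local partial isometry $v$ between them. We have
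$$\operatorname{tr}\chi_x(v^*v-vv^*)=\sum_y\big(\|\chi_yv\chi_x\|_{HS}^2-\|\chi_xv\chi_y\|_{HS}^2\big).$$
The summand is an antisymmetric, exponentially decaying current. Routing it along shortest lattice paths writes the left side as the coboundary of a bounded cochain.

**Proposition 12.** *Let $z\in\mathcal K$, with $\rho(z)\in\Delta$ in classes A, AI and AII. Then $z$ is the class of a bulk flat Hamiltonian on $\mathcal H$.*

*Proof.* By (K4), write $z=[Q']-m[E_1]$ with $Q'$ on $\mathcal H\oplus E_1^m$. The densities of $(1\pm Q')/2$ exceed those of $(1\pm\gamma)/2$ on $E_1^m$ by at least some $\delta>0$. In A, AI and AII this is the hypothesis. In the other classes an on-site symmetry exchanges the two projections, so the excess is $N$.

Choose $L\ge L_0(\delta)$ satisfying (4), put $E=E_L$, and regroup $E_1^m$ as $E^{m'}$. We show by descending induction on $j$ that $Q'$ is homotopic to $Q_j\oplus\gamma^{\oplus(m'-j)}$ for some $Q_j$ on $\mathcal H\oplus E^j$. Since density is invariant and $E$ is periodic, any such $Q_j$ has $\operatorname{dens}\frac{1\pm Q_j}2\ge\delta$.

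Let $j\ge1$. Lemma 10 gives a $\Gamma_1$-linear isometry $v:E^k\to(\mathcal H\oplus E^j,Q_j)$. By (4), the inclusion $e$ of the last summand $E$ extends to a $\Gamma_0$-linear isometry of $E^k$. Lemma 1 and (F4) for $\Gamma_0$ give a unitary $U$, connected to $1$, with $Uv\iota=e$. Then $UQ_jU^*=Q_{j-1}\oplus\gamma$, which is the inductive step. The final Hamiltonian $Q_0$ is bulk and has class $z$. ∎

### 5.3. The cohomological invariants

It remains to compute $\mathcal K$. Let $\Omega=\beta\mathbb Z^d$ be the Stone–Čech compactification, so that $\mathcal A=C(\Omega;\mathbb R)\rtimes\mathbb Z^d$. Let $Y=\Omega\times_{\mathbb Z^d}\mathbb R^d$. This compact space fibres over the $d$-torus with totally disconnected fibre $\Omega$.

**(K5)** (Connes–Thom isomorphism [Co]; real case [Ka, Sc].) There is an isomorphism $KO_s(\mathcal A)\cong KO^{d-s}(Y)$. Under it, the map $KO_s(C(\Omega;\mathbb R))\to KO_s(\mathcal A)$ becomes, up to sign, extension by zero from the open subset $\Omega\times(0,1)^d$. The same holds in complex K-theory.

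We write the argument for $KO$; the complex case is the same.

Filter $Y$ by the preimages of the skeleta of the torus. This computes the Čech cohomology of $Y$ from cubical cochains on $\mathbb R^d$ that take finitely many values. Over $\mathbb Z$ these are the bounded cochains, and there is an exact sequence
$$0\to C^*_b(\mathbb R^d;\mathbb Z)\to C_b^*(\mathbb R^d;\mathbb R)\to C^*(\mathbb R^d;\mathbb R/\mathbb Z)\to0.$$
The last complex consists of all cochains. Its only cohomology is $\mathbb R/\mathbb Z$ in degree zero, onto which the real constants map. Thus $Y$ is connected, and
$$\check H^q(Y;\mathbb Z)\cong H^q_b\qquad(q\ge1).\tag{5}$$

With finite coefficients every cochain takes finitely many values, so the cohomology is that of a point. The spectral sequence of the same filtration then gives $KO^*(Y;\mathbb Z/n)\cong KO^*(\mathrm{pt};\mathbb Z/n)$ for every $n$. Hence the reduced groups $\widetilde{KO}{}^*(Y)$ are uniquely divisible.

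The Chern character is always a rational isomorphism, so here it is an isomorphism on the reduced groups. Together with restriction to a point, it gives
$$\mathcal K\ \cong\ \pi_s(d)\ \oplus\bigoplus_{1\le q\le d,\ \ q\equiv d-s\ (\mathrm{mod}\ 4)}H^q_b.\tag{6}$$
In the complex classes the congruence is modulo 2. With $p=d-q$, the congruence says exactly that $\pi_s(p)\cong\mathbb Z$. The first component of $[\operatorname{sgn}H]$ is the *strong index* of $H$, and the others are its *Chern character classes*.

Finally, consider classes A, AI and AII. Let $\mathcal J\subset\mathcal K$ be the subgroup generated by on-site projections. By (K5), an on-site projection has only a component with $q=d$ in (6). That component is a fixed nonzero multiple of the class of its rank function. By (5), $\mathcal J$ is therefore the whole summand $H^d_b$, and on $\mathcal J$ the component $q=d$ is a nonzero multiple of $\rho$. So (6) remains an isomorphism when this component is replaced by $\rho$.

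By Propositions 11 and 12, bulk phases are in bijection with $\rho^{-1}(\Delta)\subset\mathcal K$ in these three classes, and with $\mathcal K$ in the other seven. Together with (6), this proves Theorem A. ∎
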